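# A short proof of the doubling conjecture for positive scalar curvature in dimensions at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact manifold with boundary, of dimension at least five. We prove that if the double of $X$ has positive scalar curvature, then $X$ has a metric of positive scalar curvature with strictly mean convex boundary. Rosenberg and Weinberger proved this under hypotheses on the spin structure and the fundamental group, using index theory and stable homotopy theory. Our proof needs neither those hypotheses nor those theories, and it uses no regularity theory for minimal hypersurfaces.

## 1. Introduction

All manifolds are smooth, and "psc" means positive scalar curvature. A *domain* is a compact submanifold of codimension zero. The mean curvature $H$ of a boundary is the trace of its second fundamental form, with the sign for which Euclidean balls have $H>0$. The double of $X$ is denoted $DX$.

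**Theorem A.** *Let $X$ be a compact connected manifold of dimension $n\ge5$ with non-empty boundary. The following are equivalent.*

- (a) *$DX$ has a psc metric.*
- (b) *$X$ has a psc metric with $H=0$.*
- (c) *$X$ has a psc metric with $H>0$.*

### Previous results

The implication (c)⇒(a) is the classical doubling theorem of Gromov and Lawson [GL1, Theorem 5.7], and (b)⇔(c) is elementary. See also Bär and Hanke [BH]. The implication (a)⇒(c) is the *Doubling Conjecture* of Rosenberg and Weinberger [RW, Conjecture 7.1].

Their main theorem [RW, Theorem 5.4] is Theorem A under the following extra hypotheses: $n\ge6$, $X$ is spin, and $\pi_1X$ has homological dimension less than $n$ and satisfies both the Baum–Connes conjecture with coefficients and the Gromov–Lawson–Rosenberg conjecture. Besides surgery, their proof uses $C^*$-algebraic index theory, Baum–Connes for group extensions, and relative versions of Stolz's theorem on $\mathbb{HP}^2$-bundles and of the Jung–Führing theorem. Their Theorems 3.1, 3.3 and 5.5 are companion results for simply connected and totally non-spin manifolds.

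Frenck [Fr] proved the conjecture for oriented $X$ with $n\ge5$ when the image of the fundamental group of each boundary component is a retract of $\pi_1X$. He needs a further condition if $X$ is not spin but its universal cover is. For disconnected boundary he needs either additional hypotheses or $n\le11$, because he uses generic regularity of area-minimizing hypersurfaces. Thus his result does not contain that of [RW]. Dimension three is due to Carlotto and Li [CL]. We say nothing about dimension four.

### What is new

To my knowledge, Theorem A is new in this generality. It contains [RW, Theorem 5.4], and Section 6 deduces the three companion results. One argument covers all fundamental groups, any number of boundary components, and spin, non-spin and non-orientable manifolds. It keeps the classical surgery tools that [RW] and [Fr] both use, and replaces their other machinery by basic facts about sets of finite perimeter.

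Two ideas make this possible.

1. We work in the covering of $DX$ with fundamental group $\pi_1X$. There, *any* mean convex psc domain containing $X$ can be converted into $X$ by surgery.
2. We find such a domain by smoothing a possibly singular minimizer with an explicit formula: we convolve its area measure with a bump function and take a level set.

The strategy of cutting a covering along a minimizing hypersurface and then doing surgery appears in [Fr], for finite coverings, and in a related problem in [CRZ]. The functional in Section 3 is Gromov's $\mu$-bubble functional. The principle that its minimizers have mean convex smoothings is also Gromov's [Gr], and Bi and Zhu [BZ] give a detailed proof. Both use Allard's regularity theorem. The proof in Section 4 does not, and appears to be new.

## 2. Tools and outline

Call a compact manifold *good* if it has a psc metric with $H>0$ on its boundary, which may be empty. Call a map $f\colon Z\to X$ *normal* if $TZ$ is stably isomorphic to $f^*TX$. We quote four classical results.

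**(GL) Psc surgery** [GL2, Theorem A], [SY]. Surgery of codimension at least 3 preserves psc, and changes the metric only near the surgery sphere. So interior surgery of codimension at least 3 preserves goodness.

**(LM) Mean convex handles** [LM, Theorem 3.1]. Let $\Omega$ be a domain with $H>0$ in a Riemannian $n$-manifold. Let $D$ be an $i$-disc attached orthogonally to $\partial\Omega$ from outside, with $i\le n-2$. Then every neighbourhood of $\Omega\cup D$ contains a domain with $H>0$ obtained from $\Omega$ by attaching a handle with core $D$.

**(W1) Low-dimensional surgery** [W1, Chapter 1]. Let $f\colon Z\to X$ be normal, $q\in\{1,2\}$ and $\dim Z\ge 2q+2$. Let $S^q\subset\operatorname{int}Z$ be an embedded sphere on which $f$ is null-homotopic. Then one can do surgery on $S^q$ so that the result has a normal map to $X$ equal to $f$ away from $S^q$. The surgery divides $\pi_q$ by the normal subgroup ($q=1$) or submodule ($q=2$) generated by $S^q$, and preserves the lower homotopy groups.

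**(W2) Handle trading** [W2, Theorem 3]. Let $C$ be a compact connected cobordism between $C_0$ and $C_1$, which is a product along their boundaries. Suppose that $(C,C_0)$ is $q$-connected and $q\le\dim C-4$. Then $C$ is built on $C_0$ with handles of index greater than $q$. Dually, it is built on $C_1$ with handles of index at most $\dim C-q-1$.

For a set $E$ of finite perimeter, we write $P(E)$ for its perimeter, $\mu$ for its perimeter measure, $\nu$ for its outer unit normal (defined $\mu$-almost everywhere), and $\Sigma=\operatorname{supp}\mu$. We use only the following textbook facts [Ma, Chapters 12–17]:

- compactness and lower semicontinuity;
- the divergence theorem and the first variation formula;
- the inequality $P(E\cup K)+P(E\cap K)\le P(E)+P(K)$;
- the formulas for cutting a set along almost every sphere;
- the absolute and relative isoperimetric inequalities in small balls.

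Theorem A follows from two propositions.

**Proposition 1.** *Let $N$ be a connected covering of a closed psc manifold. Then every compact subset of $N$ lies in the interior of a good domain.*

**Proposition 2.** *Let $X$ be a connected domain with non-empty boundary in a connected manifold $N$ without boundary, of dimension $n\ge5$. Suppose that $\pi_1X\to\pi_1N$ is onto and that there is a normal retraction $f\colon N\to X$. If $X$ lies in the interior of a good domain, then $X$ is good.*

**Proof of Theorem A.** (a)⇒(c). Write $DX=\partial(X\times[0,1])$. The projection onto $X=X\times\{0\}$ is a normal retraction. Let $N\to DX$ be the covering corresponding to the subgroup $\pi_1X$. Then $X$ lifts to $N$, the map $\pi_1X\to\pi_1N$ is onto, and $N\to DX\to X$ is a normal retraction. Apply Propositions 1 and 2.

(c)⇒(a) is [GL1, Theorem 5.7].

(b)⇒(c). Multiply the metric by $e^{2\varepsilon\psi}$, where $\partial_\nu\psi=1$ on $\partial X$ and $\varepsilon>0$ is small.

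(c)⇒(b). Solve the coercive linear problem
$$-\tfrac{4(n-1)}{n-2}\Delta w+\operatorname{scal}\cdot w=1\ \text{ in }X,\qquad \tfrac{2(n-1)}{n-2}\partial_\nu w+Hw=0\ \text{ on }\partial X.$$
By the maximum principle $w>0$. Multiplying the metric by $w^{4/(n-2)}$ gives a psc metric with $H=0$. ∎

## 3. A compact minimizer

If $N$ is compact, Proposition 1 holds with the domain $N$. So assume that $N$ is non-compact, and let $n=\dim N$.

**Lemma 3.** *Let $K\subset N$ be a non-empty domain. There are a complete psc metric on $N$, a smooth function $h$, and a relatively compact set $E$ minimizing*
$$F(E)=P(E)-\int_E h\,dV,$$
*such that $E$ contains almost all of $K$ and $h>0$ on $\Sigma$.*

The idea is to make area expensive far from $K$ by a slowly growing conformal factor.

**Proof.** *The metric.* Let $g$ be the lifted psc metric, and fix $o\in N$. Take a finite partition of unity on the base, supported in small balls, and lift it to a partition of unity $\{\chi_\alpha\}$ on $N$. Put
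$$\rho=\sum_\alpha c_\alpha\chi_\alpha,\qquad c_\alpha=\operatorname{dist}(o,\operatorname{supp}\chi_\alpha).$$
The difference $c_\alpha-\operatorname{dist}(o,\cdot)$ is uniformly bounded on $\operatorname{supp}\chi_\alpha$, and $\sum\chi_\alpha=1$. Hence $\rho\ge0$ is proper and has bounded first and second derivatives.

For $\varphi=\varepsilon\rho$, the complete metric $\hat g=e^{2\varphi}g$ has scalar curvature
$$e^{-2\varphi}\bigl(\operatorname{scal}_g-2(n-1)\Delta\varphi-(n-1)(n-2)|\nabla\varphi|^2\bigr).\tag{1}$$
Fix $\varepsilon>0$ so small that this is positive. From now on, quantities refer to $\hat g$ unless marked with $g$.

*The function.* Choose a compactly supported vector field $\xi$ with $|\xi|\le1$ that equals the outer unit normal on $\partial K$. Choose a smooth function $h_0>0$ such that
$$h_0>\operatorname{div}\xi\ \text{ on }K,\qquad h_0e^{\varphi}\text{ is bounded},\qquad A:=\int_Nh_0\,dV<\infty.$$
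Let $R>\max_K\varphi$ be a number to be fixed at the end. Choose a smooth $h$ with $-e^{-\varphi}\le h\le h_0$, such that $h=h_0$ on $\{\varphi\le R\}$ and $h=-e^{-\varphi}$ outside a compact set.

*Existence.* We have
$$F(E)+A=P(E)+\int_E(h_0-h)\,dV+\int_{N\setminus E}h_0\,dV.$$
All three terms are non-negative and lower semicontinuous under $L^1_{\rm loc}$ convergence. By compactness, $F$ has a minimizer $E$ among all sets of finite perimeter. Since $F(E)\le F(\emptyset)=0$, each term is at most $A$. In particular $P(E)\le A$. Also $\operatorname{vol}_gE<\infty$, because $(h_0-h)\,dV\ge dV_g$ outside a compact set.

*$E$ contains $K$.* By the divergence theorem,
$$P(E\cup K)-P(E)\le P(K)-P(E\cap K)\le\int_{K\setminus E}\operatorname{div}\xi\,dV.$$
Thus $0\le F(E\cup K)-F(E)\le\int_{K\setminus E}(\operatorname{div}\xi-h)\,dV$, which forces $K\setminus E$ to be null.

*Confinement.* We use De Giorgi's density argument. The positive constants $c,C,s_0$ below are independent of $x$ and $R$, because small $g$-balls are isometric to balls in the closed base.

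Let $B_s$ be the $g$-ball of radius $s$ about $x\in N$. Let $G$ be either $E$ or $N\setminus E$, and put $v(s)=\operatorname{vol}_g(G\cap B_s)$. Compare $E$ with $E\setminus B_s$ in the first case, and with $E\cup B_s$ in the second. For almost every small $s$, this gives
$$P(G;B_s)\le\operatorname{area}(G\cap\partial B_s)+\int_{G\cap B_s}|h|\,dV.$$
On $B_1$ we have $|\varphi-\varphi(x)|\le C$ and $|h|\le Ce^{-\varphi}$. Dividing by $e^{(n-1)\varphi(x)}$ therefore gives $P_g(G;B_s)\le C(v'+v)$. By the isoperimetric inequality,
$$c\,v^{1-1/n}\le P_g(G\cap B_s)=P_g(G;B_s)+v'\le C(v'+v).$$
Since $v\le Cs^n$, the term $Cv$ can be absorbed on the left for $s\le s_0$. Integrating $(v^{1/n})'\ge c$, we obtain:
$$\text{if }v(s)>0\text{ for all }s>0,\text{ then }v(s_0)\ge c.\tag{2}$$

Take $G=E$. As $\operatorname{vol}_gE<\infty$, (2) shows that $E$ is relatively compact after removing a null set.

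If $x\in\Sigma$, then (2) applies to both $E$ and $N\setminus E$. The relative isoperimetric inequality gives $P_g(E;B_{s_0})\ge c$, and hence
$$c\,e^{(n-1)\varphi(x)}\le P(E)\le A.$$
So $\varphi$ is bounded on $\Sigma$ independently of $R$. Choose $R$ larger than this bound. Then $h=h_0>0$ on $\Sigma$. ∎

## 4. Smoothing by convolution

Keep the metric and the objects of Lemma 3. The set $\Sigma$ is compact and non-empty. The indicator function of $E$ is almost everywhere constant on each component of $N\setminus\Sigma$. Let $U$ be the union of the components on which it equals 1. Then $U$ is open and relatively compact, $\partial U\subset\Sigma$, and $\operatorname{int}K\subset U$. Put $d=\operatorname{dist}(\cdot,\Sigma)$.

For a large integer $m$, put $\delta=m^{-1/2}$ and
$$u(x)=\frac1{2m(m+1)}\int\bigl(1-m\operatorname{dist}(x,y)^2\bigr)_+^{\,m+1}\,d\mu(y).$$
This function is of class $C^m$, and it is positive exactly where $d<\delta$.

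**Lemma 4.** *If $m$ is large enough, then at every $x\in U$ with $\delta/2\le d(x)<\delta$, the Hessian of $u$ has positive trace on every hyperplane of $T_xN$.*

**Proof.** Constants in $O(\cdot)$ are independent of $m$, of $x$ and of the hyperplane. Take $m$ so large that, on the $2\delta$-neighbourhood of $\Sigma$, the injectivity radius exceeds $\delta$ and $h>0$.

*Notation.* Let the hyperplane be $e^\perp$, with $|e|=1$. For $y\in B_\delta(x)$ write
$$z=\exp_x^{-1}y=ae+p,\qquad p\perp e,\qquad r=|z|.$$
We also regard $e,z,p$ as vector fields on $B_\delta(x)$, by parallel transport along geodesics from $x$. Then $z=r\nabla r$, and the usual expansions in normal coordinates give $\nabla z=\mathrm{Id}+O(\delta^2)$ and $\nabla e=O(\delta)$. Since $ae-p=2\langle z,e\rangle e-z$, it follows that
$$\nabla(ae-p)=2\,e\otimes e-\mathrm{Id}+O(\delta^2).\tag{3}$$
Put
$$k=(1-mr^2)_+^m,\qquad \ell=2m^2(1-mr^2)_+^{m-1},\qquad I=\int k\,d\mu>0,$$
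where $k$ and $\ell$ vanish outside $B_\delta(x)$. As functions of $y$, they satisfy
$$\nabla k=-\ell z,\qquad \ell\ge2\delta^{-4}k.\tag{4}$$
Since $B_{\delta/2}(x)\subset U$, we have $r\ge\delta/2$ on $\Sigma$ and almost everywhere outside $E$.

Suppose, for a contradiction, that the trace of $\nabla^2u(x)$ on $e^\perp$ is at most 0. Differentiating under the integral gives
$$\nabla^2u(x)=\int(\ell\,z\otimes z-k\,\mathrm{Id})\,d\mu+O(\delta^2)I.$$
Therefore
$$\int\bigl(\ell|p|^2-(n-1)k\bigr)\,d\mu\le O(\delta^2)I.\tag{5}$$
By (4), and then by the Cauchy–Schwarz inequality,
$$\int k|p|^2\,d\mu=O(\delta^4)I,\qquad \int k|p|\,d\mu=O(\delta^2)I.\tag{6}$$

Let $\top$ denote projection onto $\nu^\perp$, and let $\operatorname{div}^\top Y$ be the trace of $\nabla Y$ on $\nu^\perp$. The first variation of $F$ at $E$ vanishes:
$$\int\operatorname{div}^\top Y\,d\mu=\int h\langle Y,\nu\rangle\,d\mu.\tag{7}$$
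We apply this to the reflected position field $Y=k\,(ae-p)$. We shall see that the left side is at most of order $\delta^2I$, while the right side is at least of order $\delta I$.

*The left side of (7).* By (3) and (4),
$$\begin{aligned}\operatorname{div}^\top Y&=k\bigl(2|e^\top|^2-(n-1)+O(\delta^2)\bigr)-\ell\bigl(a^2|e^\top|^2-|p^\top|^2\bigr)\\&\le\ell|p|^2-(n-1)k+(2k-\ell a^2)|e^\top|^2+O(\delta^2)k.\end{aligned}$$
On $\Sigma$ we have $r\ge\delta/2\ge\delta^2$, so $\ell\ge2k/r^2$ by (4). Hence
$$2k-\ell a^2\le 2k|p|^2/r^2\le8\delta^{-2}k|p|^2.$$
Now (5) and (6) give
$$\int\operatorname{div}^\top Y\,d\mu\le O(\delta^2)I.\tag{8}$$

*The right side of (7).* We have $Y=kz-2kp$, and $h=h(x)+O(\delta)$ on $B_\delta(x)$. So by (6),
$$\int h\langle Y,\nu\rangle\,d\mu=h(x)\int k\langle z,\nu\rangle\,d\mu+O(\delta^2)I.\tag{9}$$
Where $r\ge\delta/2$, (4) gives $k\operatorname{div}z\le 2nk\le\ell r^2/2$ for large $m$. The divergence theorem on $N\setminus E$ thus yields
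$$\int k\langle z,\nu\rangle\,d\mu=\int_{N\setminus E}(\ell r^2-k\operatorname{div}z)\,dV\ge\frac\delta4\int_{N\setminus E}\ell r\,dV.\tag{10}$$

Finally, $F(E)\le F(E\cup B_s(x))$ and $h>0$ on $B_\delta(x)$. Hence
$$\mu(B_s(x))\le\operatorname{area}(\partial B_s(x)\setminus E)\quad\text{for almost every }s<\delta.$$
Regard $k$ and $\ell$ as functions of the radius. Multiply by $-k'(s)=s\,\ell(s)$ and integrate over $0<s<\delta$, to get
$$I\le\int_{N\setminus E}\ell r\,dV.\tag{11}$$

Combining (7)–(11) and dividing by $I$ gives $h(x)\,\delta/4\le O(\delta^2)$. This is impossible for large $m$, because $h$ has a positive lower bound near $\Sigma$. ∎

**Proof of Proposition 1.** Choose the domain $K$ to contain the given compact set in its interior. Choose $m\ge n$ so large that Lemma 4 holds and the compact set lies in $U\cap\{d\ge\delta\}$, where $u=0$. By Sard's theorem, $u$ has a regular value $t$ with
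$$0<t<\min\{u(x):d(x)\le\delta/2\}.$$
Put $\Omega=\{x\in U:u(x)\le t\}$. It is a closed subset of the compact set $U\cap\{d\ge\delta/2\}$, and its interior contains the given compact set.

The boundary of $\Omega$ is the $C^m$ hypersurface $U\cap\{u=t\}$, on which $\delta/2<d<\delta$. Its outer normal is $\nabla u/|\nabla u|$, so Lemma 4 gives
$$H=\frac{\operatorname{tr}_{(\nabla u)^\perp}\nabla^2u}{|\nabla u|}>0.$$
A $C^2$-small perturbation makes the boundary smooth and keeps $H>0$. The metric $\hat g$ is psc, so the resulting domain is good. ∎

## 5. Surgery back to $X$

We first record the intrinsic form of (LM); compare [LM] and [Fr].

**Lemma 5.** *Attaching a handle of index $i\le n-2$ to a good $n$-manifold $\Omega$ gives a good manifold.*

**Proof.** Extend the metric $g$ of $\Omega$ over the handle and an outer collar, so that the core disc $D$ meets $\partial\Omega$ orthogonally. The points of $D$ where $\operatorname{scal}_g\le0$ form a compact set disjoint from $\Omega$. Let $\chi\ge0$ be a smooth function that equals 1 on this set and is supported in a small neighbourhood of it. Then $\psi=\chi\operatorname{dist}(\cdot,D)^2$ is smooth and vanishes near $\Omega$.

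Along $D$ we have $\psi=0$, $\nabla\psi=0$ and $\Delta\psi=2(n-i)\chi$. By (1), the scalar curvature of $e^{-2\tau\psi}g$ along $D$ is
$$\operatorname{scal}_g+4\tau(n-1)(n-i)\chi.$$
For large $\tau$, this metric is therefore psc on a neighbourhood of $\Omega\cup D$. Apply (LM) in that neighbourhood. (For $i=0$, take a small ball.) ∎

**Proof of Proposition 2.** Let $\Omega$ be a good domain with $X\subset\operatorname{int}\Omega$. We may assume that $\Omega$ is connected. Put $W=\Omega\setminus\operatorname{int}X$, a cobordism between $\partial X$ and $\partial\Omega$.

*Step 1. Every path in $W$ with endpoints in $\partial X$ is homotopic in $N$, relative to its endpoints, to a path in $\partial X$.*

Lift the path to the universal cover $\tilde N$. The preimage $\tilde X$ of $X$ is connected, because $\pi_1X\to\pi_1N$ is onto. Suppose that the endpoints of the lift lie on different components of $\partial\tilde X$. Push the interior of the path off $\tilde X$, and close it up through $\operatorname{int}\tilde X$. This gives a loop that crosses a component of $\partial\tilde X$ exactly once. That is impossible, since mod 2 intersection numbers of loops with properly embedded hypersurfaces vanish in a simply connected manifold.

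So the endpoints are joined by a path in $\partial\tilde X$. The two paths are homotopic in $\tilde N$, and we project the homotopy to $N$.

*Step 2. We construct a good manifold $Y$ with boundary $\partial X$.*

Each component $W_j$ of $W$ meets $\partial X$, because $\Omega$ is connected. By Step 1, it contains exactly one component $\partial_jX$ of $\partial X$. Choose finitely many loops $\gamma$, based in $\partial_jX$, that generate $\pi_1W_j$. For each $\gamma$, Step 1 gives a loop $\lambda$ in $\partial_jX$ such that $\gamma\lambda^{-1}$ is null-homotopic in $N$. Its image under $f$ is then null-homotopic in $X$.

Represent the classes $\gamma\lambda^{-1}\in\pi_1W_j$ by disjoint circles in $\operatorname{int}W$, and do surgery on them by (W1). We obtain a manifold
$$\Omega'=X\cup_{\partial X}W'$$
with a normal retraction onto $X$. It is good by (GL), since circles have codimension $n-1\ge3$.

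Each map $\pi_1\partial_jX\to\pi_1W_j'$ is now onto, so $(W_j',\partial_jX)$ is 1-connected. Since $n\ge5$, (W2) shows that $W'$ is built on $\partial\Omega'$ with handles of index at most $n-2$. Glue a second copy of $W'$ to $\Omega'$ along $\partial\Omega'$. By Lemma 5,
$$Y=\Omega'\cup_{\partial\Omega'}W'$$
is good, and its boundary is $\partial X$.

*Step 3. $X$ is obtained from $Y$ by interior surgeries of codimension at least 3.*

This is the standard bordism argument of [GL2]. Put $V=\Omega'\times[0,1]$. Then
$$\partial V=D\Omega'=X\cup_{\partial X}Y.$$
So $V$ is a cobordism between $Y$ and $X$, which we may regard as a product along their common boundary. It has dimension $n+1\ge6$ and a normal retraction onto $X$, again denoted $f$.

The kernel of $f_*\colon\pi_1V\to\pi_1X$ is normally generated by the elements $\gamma\,f_*(\gamma)^{-1}$, where $\gamma$ runs over a finite generating set of $\pi_1V$. Kill these by interior surgery, using (W1). Then $\pi_1X\to\pi_1V$ is an isomorphism.

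The retraction now gives
$$\pi_2V=\pi_2X\oplus\ker f_*,\qquad \ker f_*\cong\pi_2(V,X)\cong H_2(\tilde V,\tilde X),$$
where tildes denote universal covers. By (W2), $V$ is built on $X$ without 0- and 1-handles. So this $\mathbb Z[\pi_1X]$-module is generated by the finitely many 2-handles. Represent its generators by disjoint embedded 2-spheres and kill them, again using (W1). Then $(V,X)$ is 2-connected.

By (W2), $V$ is built on $Y$ with handles of index at most $n-2$. Each handle performs an interior surgery on a sphere of dimension at most $n-3$, or, for index 0, adds a disjoint copy of $S^n$. By (GL), $X$ is good. ∎

This completes the proof of Theorem A.

## 6. The companion results of Rosenberg and Weinberger

The other main results of [RW] combine Theorem A with known criteria for *closed* manifolds to have psc. We quote the same criteria as [RW] and follow their short deductions. None of these criteria was used above.

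Write $\partial_jX$ for the components of $\partial X$. A manifold is *totally non-spin* if its universal cover is not spin.

**Corollary 6** ([RW, Theorem 5.5]). *Let $X$ be as in Theorem A, oriented and totally non-spin. If $\Gamma=\pi_1X$ has homological dimension at most $n-2$, then* (a), (b) *and* (c) *hold.*

**Proof.** Let $\Lambda_j\subset\Gamma$ be the image of $\pi_1\partial_jX$. Then $\pi=\pi_1DX$ is the fundamental group of a graph of groups, with two vertex groups $\Gamma$ and edge groups $\Lambda_j$. Consider the Mayer–Vietoris sequence
$$H_n(\Gamma)^2\to H_n(\pi)\to\bigoplus_jH_{n-1}(\Lambda_j).$$
The outer terms vanish, since homological dimension does not increase on passing to subgroups. So $H_n(\pi)=0$.

The Stolz–Jung theorem [Fü, Theorem 1.2] says that a closed connected oriented totally non-spin manifold of dimension $n\ge5$ has psc if its fundamental class vanishes in $H_n(\pi_1;\mathbb Z)$. This gives (a), and Theorem A gives the rest. ∎

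Orientability is implicit in [RW, Theorem 5.5], whose proof quotes the same oriented theorem. The vanishing above holds for all local coefficients, so the non-orientable case follows in the same way from the twisted Stolz–Jung theorem stated in [HJ].

**Corollary 7** ([RW, Theorems 3.1 and 3.3]). *Let $X$ be as in Theorem A, with $n\ge6$ and with $X$ and all $\partial_jX$ simply connected. Consider the further conditions:*

- (d) *$X$ has a psc metric that is a product near $\partial X$;*
- (e) *every $\partial_jX$ has a psc metric;*
- (f) *(for $X$ spin) every $\alpha$-invariant $\alpha(\partial_jX)\in KO_{n-1}$ vanishes.*

*If $X$ is spin, then* (a)–(f) *are equivalent. If no $\partial_jX$ is spin, then* (a)–(e) *all hold.*

**Proof.** Clearly (d)⇒(b).

Next we show (e)⇒(d) in both cases. Do interior surgery on generators of the kernel of $w_2\colon\pi_2X\to\mathbb Z/2$. This gives a manifold $X'$ with $(X',\partial_1X)$ 2-connected. By (W2), $X'$ is built on the remaining boundary components, if any, with handles of index at most $n-3$. By Gajer's theorem [Ga], psc metrics with product collars extend over such handles, again with product collars. The surgeries that recover $X$ from $X'$ have codimension 3, so (GL) gives (d).

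If no $\partial_jX$ is spin, then (e) holds, because closed simply connected non-spin manifolds of dimension at least 5 have psc [GL2, Corollary C].

Suppose that $X$ is spin. The implication (f)⇒(e) is Stolz's theorem [St]. For (a)⇒(f), collapse the complement of a bicollar of $\partial_jX$ to get a map $DX\to S^1$ with regular fibre $\partial_jX$. Its class in
$$KO_n(S^1)=KO_n\oplus KO_{n-1}$$
has second component $\alpha(\partial_jX)$. This class vanishes when $DX$ has psc, by Rosenberg's index obstruction for the group $\mathbb Z$ [Ro].

Theorem A supplies the remaining implications. ∎

The appeal to Stolz's theorem here is unavoidable: for a cylinder $X$, the implication (f)⇒(e) is that theorem.
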